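# Almost all orientably regular maps are chiral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the proportion of reflexible maps among the orientably regular maps of genus between 2 and $g$ tends to zero faster than any power of $g$. This answers a question of Conder. Moreover, almost all these maps have a chirality group of order at least $g^\eta$, for a fixed $\eta>0$. The proof also determines the leading constant in the normal subgroup growth of free groups.

## 1. Introduction

Logarithms are to base 2, and $s_n(\Lambda)$ is the number of normal subgroups of index at most $n$ in $\Lambda$.

An orientably regular hypermap with $n$ darts corresponds to a normal subgroup $N$ of index $n$ in the even subgroup $\Lambda^+\cong F_2$ of $\Lambda=C_2*C_2*C_2$. For maps one takes instead
$$\Lambda=\Delta=\langle\alpha,\beta,\gamma\mid\alpha^2,\beta^2,\gamma^2,(\alpha\beta)^2\rangle=V_4*C_2,\qquad \Delta^+\cong C_2*\mathbb Z .$$
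The mirror image corresponds to the conjugate $N^r$ of $N$ by an odd element. The map or hypermap is *reflexible* if $N=N^r$, and *chiral* otherwise.

Breda d'Azevedo, Jones, Nedela and Škoviera [BJNS] measure chirality by comparing $N$ with its smallest reflexible cover $N\cap N^r$. The *chirality group* is $N/(N\cap N^r)$, and its order is the *chirality index*. We use this comparison for enumeration.

### Previous results

Conder [Co] calls it the most important unanswered question on regular maps whether chirality is more prevalent than reflexibility. The count must be cumulative, since infinitely many genera carry no chiral map [CST].

- Chiral maps of every hyperbolic type exist [CHNS].
- Chen and Tang [CT] proved that chirality is generic when the automorphism group is $S_n$ or $A_n$.
- Drmota and Nedela [DN] proved that it is generic for maps with no regularity assumption.
- Mann [M] and Lubotzky [L] showed that $s_n(F_d)$ lies between $n^{c_1\log n}$ and $n^{c_2\log n}$, with $c_1<c_2$. Schlage-Puchta and Wolfart [SW] gave bounds of this form for regular hypermaps counted by genus.
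- For $d$-generator groups of order $p^k$, Jaikin-Zapirain [J] obtained the lower bound $p^{(d-1)k^2/4+o(k^2)}$ and the upper bound $p^{(d-1)k^2/2+o(k^2)}$.

Reflexible maps also have growth of type $n^{\log n}$, so these results do not compare the two classes.

### New results

**Theorem 1.** There are $g^{(1/4+o(1))\log g}$ orientably regular maps of genus between $2$ and $g$. There exist $\delta,\eta>0$ such that, for large $g$, at most $g^{(1/4-\delta)\log g}$ of them have chirality index at most $g^\eta$. In particular, almost all are chiral.

**Theorem 2.** There are $g^{(1/2+o(1))\log g}$ orientably regular hypermaps of genus between $2$ and $g$, of which $g^{(1/4+o(1))\log g}$ are reflexible. Almost all have chirality index greater than $g^{1/7}$.

Both theorems also hold with "at most $g$ darts" in place of the genus condition. They follow from the next result.

**Theorem 3.**

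(a) Let $\Gamma$ be the free product of $d$ copies of $\mathbb Z$ and $r$ copies of $C_2$, with $\mu=d+r/2-1>0$. Then
$$s_n(\Gamma)=n^{(\mu/2+o(1))\log n}.$$

(b) $\displaystyle\limsup_{n\to\infty}\frac{\log s_n(\Delta)}{\log^2n}<\frac14$.

In particular, for fixed $d\ge2$ there are $n^{((d-1)/2+o(1))\log n}$ groups of order at most $n$ that can be generated by $d$ elements.

The upper bounds use the classification of finite simple groups. We do not compute $\delta$, and we do not treat maps of one fixed type.

## 2. Theorem 3 implies Theorems 1 and 2

The groups $C_2*\mathbb Z$, $F_2$ and $C_2*C_2*C_2$ have $\mu=\frac12,1,\frac12$ respectively. The subgroups constructed in Section 3 lie in the even subgroup. This gives the three asymptotic counts by number of darts.

Suppose that $N$ has index at most $n$ in $\Lambda^+$ and chirality index at most $n^\eta$. Then $N\cap N^r$ is normal in $\Lambda$, of index at most $2n^{1+\eta}$. We recover $N$ from it by listing at most $\eta\log n$ generators of the chirality group. So there are at most
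$$s_{2n^{1+\eta}}(\Lambda)\,n^{\eta(1+\eta)\log n}$$
such $N$. For maps, apply Theorem 3(b) with $\eta$ small. For hypermaps, note that $(1+\eta)^2/4+\eta(1+\eta)<1/2$ when $\eta=1/7$.

Finally, in genus $g\geq2$ the number $n$ of darts satisfies $2(g-1)<n\le84(g-1)$. Only polynomially many orientably regular hypermaps with at most $n$ darts have genus 0 or 1. Hence the estimates transfer to counts by genus. ∎

From now on $\Gamma$ is as in Theorem 3(a), $\mathcal X$ is its standard generating set, and $\mathcal I\subseteq\mathcal X$ is the set of generators of order 2.

## 3. The lower bound

As in [M, BS], we obtain normal subgroups from submodules. Let $\Gamma^+$ be the kernel of the sign homomorphism, which sends every generator to $-1$. It is free of rank $1+2\mu$.

**Lemma 4.** Let $H$ be a finite 2-quotient of $\Gamma$ through which the sign factors, with nonabelian even subgroup $H^+$. For odd $m$ put $w=\lfloor(m-1)|H|/32\rfloor$. If $m$ is large, some normal subgroup $M\le\Gamma^+$ of $\Gamma$ satisfies $\log|\Gamma:M|\le(32\mu+1)w$ and maps $\Gamma$-equivariantly onto $(\mathbb F_2H)^w$.

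*Proof.* Send the generators to reflections generating the dihedral group of order $2m$. Together with $H$, this gives a quotient $\Gamma/M_0=O\rtimes H$, where $O=C_m$. Put $M=M_0^2$ and $K=M_0/M$. Then $\dim K=1+\mu m|H|$, which gives the index bound.

Commutators embed $\bigwedge^2K$ in $M/[M,M_0]M^2$. The $O$-fixed part of the latter module is a direct summand, and free $\mathbb F_2H$-modules are injective. It therefore suffices to find a free submodule of rank $w$ in $(\bigwedge^2K)^O$. The largest such rank is the rank of the norm element of $H$, so we may extend scalars to $F=\overline{\mathbb F}_2$.

Put $G^+=O\times H^+$. The relation sequence
$$0\to K\to(\mathbb F_2G^+)^{1+2\mu}\to\mathbb F_2G^+\to\mathbb F_2\to0$$
shows that, for each nontrivial character $\chi$ of $O$, the $\chi$-eigenspace of $K\otimes F$ is a nonzero free $FH^+$-module. Let $v$ belong to a free basis of it.

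The vectors $hv\wedge h'v$, with $h\in H^+$ and $h'\notin H^+$, are independent, fixed by $O$, and permuted by $H$. The orbit of $v\wedge h'v$ is regular unless $h'^2=1$, and it determines $h'$ up to inversion. An automorphism of a nonabelian group inverts at most three quarters of its elements, so there are at least $|H|/16$ regular orbits. Now sum over the $(m-1)/2$ pairs $\{\chi,\chi^{-1}\}$. ∎

Fix $t\geq3$ and let $W=W_1\oplus\dots\oplus W_t$, with each $W_s=\mathbb F_2^w$. Let $U$ be the group of $g$ with $(g-1)W_s\subseteq\bigoplus_{s'>s}W_{s'}$ for all $s$.

For $e\in\{0,1\}$ define an involution $\sigma_e\in U$ as follows: $\sigma_e-1$ maps $W_s$ identically to $W_{s+1}$ if $s<t$ and $s\equiv e\pmod 2$, and kills the other blocks. Its centralizer in $U$ has order at most $2^{t^2w^2/4+O(tw^2)}$. Indeed, the $\sigma_e$-homomorphisms between two of the summands $W_s\oplus W_{s+1}$ form a space of dimension $2w^2$.

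Assign $\sigma_0$ or $\sigma_1$ to each generator, using both. Send a generator of order 2 to any $U$-conjugate of its $\sigma_e$. Send a generator of infinite order to any element of $U$ with the same blocks $W_s\to W_{s+1}$ as its $\sigma_e$. This gives at least
$$2^{(d/2+r/4)t^2w^2-O(tw^2)}$$
representations.

Let $I$ be the augmentation ideal of $\mathbb F_2\Gamma$. In every one of these representations, $I^sW=\bigoplus_{s'>s}W_{s'}$. So they all factor through one finite 2-group $H$, independent of $w$, which we enlarge to satisfy Lemma 4. The basis of $W_1$ gives an epimorphism $(\mathbb F_2H)^w\to W$.

Representations giving the same kernel are conjugate under the stabilizer of the flag, which has order at most $2^{t(t+1)w^2/2}$. We obtain $2^{\mu t^2w^2/2-O(tw^2)}$ normal subgroups of index at most $2^{(t+32\mu+1)w}$. The available values of $w$ have bounded gaps. Letting $w\to\infty$ and then $t\to\infty$ proves the lower bound in Theorem 3(a).

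## 4. Preparation for the upper bounds

As in [M, L], we count normal series one factor at a time. The *cost* of a choice is the logarithm of the number of possibilities. Implied constants depend only on $\Gamma$.

### 4.1 Quoted results

Let $T$ be a nonabelian finite simple group, and let $v_2$ be the 2-adic valuation.

**(F1)** There are at most two such groups of each order, $H_2(T,\mathbb Z)$ is 2-generated, and $|\mathrm{Out}\,T|\le\log|T|$. These follow from the tables in [GLS]; the last was observed by Kohl. Consequently
$$1+v_2|\mathrm{Out}\,T|\le\tfrac5{16}\log|T|\qquad(T\ne A_5,A_6).$$
This is immediate if $v_2|\mathrm{Out}\,T|\ge4$. Otherwise only the groups of order below 7200 need inspection.

**(F2)** For every module $M$ over a field, $\dim H^i(T,M)\le17.5\dim M$ for $i=1,2$ [GKKL]. By the Künneth formula, $\dim H^i(T^l,M)=O(\dim M)$ for $i=1,2$ whenever $M$ is semisimple without nonzero fixed vectors.

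**(F3)** A completely reducible subgroup of $GL_m(2^e)$ has at most $3m/2$ composition factors of order 2 [GGLV].

### 4.2 Equivariant central extensions

Let $\Gamma$ act on a finite group $A$ and on a finite abelian group $\hat B$. Let $E=E(A,\hat B)$ be the group, under Baer sum, of classes of central extensions $\hat B\to\tilde A\to A$ with a compatible action of $\Gamma$. The classes that split as extensions of groups form the subgroup
$$E_1=H^1(\Gamma,\mathrm{Hom}(A,\hat B)).$$

If $A=T^l$ is a chief factor, then $E$ embeds in $\mathrm{Hom}_\Gamma(H_2(A,\mathbb Z),\hat B)$, so $|E|\le|\hat B|^2$.

If $A$ is abelian, commutators give a homomorphism $\omega:E\to\mathrm{Hom}_\Gamma(\bigwedge^2A,\hat B)$. Let $E_0$ be its kernel. Then $E_0/E_1$ embeds in $\mathrm{Ext}(A,\hat B)^\Gamma$. If $A$ has exponent $p$, this last group is $\mathrm{Hom}_\Gamma(A,\hat B/p\hat B)$.

Suppose that $A=M/M'$ is a normal section of $\Gamma$, and that $M$ acts trivially on $\hat B$. Pushing out $M$ along $f\in\mathrm{Hom}_\Gamma(M',\hat B)$ gives a class $\varepsilon_f\in E$. It is additive in $f$, and vanishes exactly when $f$ extends equivariantly to $M$.

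When $A$ is abelian, $g\in M$ acts on any extension $\varepsilon$ by $\tilde v\mapsto\rho(\varepsilon)(g)(v)\,\tilde v$, where $\rho(\varepsilon)(g)\in\mathrm{Hom}(A,\hat B)$. On a pushout this action is inner, so
$$\rho(\varepsilon_f)(g)=\omega(\varepsilon_f)(gM',\,\cdot\,).\tag{1}$$
Both $\rho$ and $\omega$ are additive and commute with pullback by $\mathrm{Aut}_\Gamma(A)$.

### 4.3 A normal series

Put $k=\log n$. We use a parameter $J$, a number $J_1=O(J^2)$ specified below, and an integer $Q$ sufficiently large in terms of $J$ and $\Gamma$.

Let $C$ be the verbal subgroup of $\Gamma$ defined by the laws of $\mathrm{Sym}(Q)$. It has finite index, and acts trivially on every $\Gamma$-group of order at most $Q$. *Bounded* means bounded in terms of $J$ and $\Gamma$. We let $J\to\infty$ with $k$, so slowly that all the bounded quantities below are $O(\log k)$.

Since $N/(N\cap C)$ has bounded order, recovering $N$ from $N\cap C$ costs $o(k^2)$. It suffices, therefore, to count normal subgroups $N\le C$ of $\Gamma$ with $|C:N|\le2^k$.

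**Lemma 5.** Each such $N$ has a series $C=N_0>\dots>N_s=N$ of normal subgroups of $\Gamma$, with factors $A_i=N_i/N_{i+1}$ of the following kinds.

- *Nonabelian:* a nonabelian chief factor of order greater than $2^J$.
- *Thin:* an abelian group of prime-power order at most $2^{J_1}$. The ranks of the thin factors sum to $o(k)$.
- *Large unit:* an abelian chief factor of order greater than $2^J$.
- *Small unit:* a cyclic $\mathbb F_p\Gamma$-module of order at most $2^{J_1}$, whose composition factors have order at most $2^J$.

A unit of exponent $p$ is called a $p$-unit. Each small unit is either *wide*, in which case its order is at least $2^{\sqrt J}$, or *attached*. Attached units have two properties.

(i) The number of attached 2-units is $O(k_L)$, where $k_L$ is the total dimension of the large 2-units.

(ii) Let $A_i$ be an attached $p$-unit. Put $q=4$ if $p=2$, and $q=p$ otherwise. Let $\hat B$ be a $\Gamma$-module, free over $\mathbb Z/q$, of order at most $2^{2J_1}$, with composition factors of order at most $2^J$. Then $\varepsilon_f\in E_1$ for all $f\in\mathrm{Hom}_\Gamma(N_{i+1},\hat B)$.

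*Proof.* We use a variant of Segal's quasi-minimal normal subgroups [Se]. Suppose that the series has been built from $N$ up to $M$. Call an element of $C/M$ *short* if its normal closure in $\Gamma/M$ has order less than $2^J$. Short elements are central in $C/M$.

If all elements of prime-power order are short, then $C/M$ is abelian of bounded exponent, hence of bounded order. Finish the series with chief factors, and declare them thin.

Otherwise choose $L\le C/M$, normal in $\Gamma/M$, minimal subject to containing a non-short element $z$ of prime-power order. Then $L$ is the normal closure of $z$. Let $A=L/L_1$ be a chief factor. By minimality, $L_1$ is central in $C/M$ and its composition factors have order less than $2^J$. If $|A|>2^J$, then no proper $\Gamma$-invariant subgroup of $L$ covers $A$.

*Suppose $A=T^l$ is nonabelian.* Then $|A|>Q$ and $L$ is perfect, so $L_1$ is a quotient of $H_2(T,\mathbb Z)^l$. Each Sylow subgroup of $L_1$ is the normal closure of two short elements. Use these Sylow subgroups as thin factors. Their ranks sum to at most $2J\cdot2^J\le(\log|A|)/J$.

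*Suppose $|A|=p^a$.* Then $L$ is nilpotent, hence a $p$-group. Choose conjugates $z_1,\dots,z_a$ of $z$ mapping to a basis of $A$. Consider the following $O(a)$ elements of $L_1$: the element $z^p$, the commutators $[z,z_l]$, and relators expressing each $xz_lx^{-1}$, for $x\in\mathcal X$, in terms of this basis. Modulo their normal closure, the $z_l$ generate $L$, and $L$ is elementary abelian. So these elements normally generate $L_1$.

If $|A|\le2^J$, it follows that $|L|\le2^{J_1}$ for a suitable $J_1=O(J^2)$. Then $L$ is central in $C/M$, and is a cyclic module. The layers $p^cL/p^{c+1}L$ have nonincreasing orders. Use those of order at least $2^{\sqrt J}$ as wide units, and the remainder as one thin factor. Its rank is at most $\sqrt J\le(\log|L|)/\sqrt J$.

If $|A|>2^J$, use $A$ as a large unit. Let $\tilde L$ be either $L$ or a pushout of it along a map as in (ii), defined on the preimage of a $\Gamma$-invariant subgroup of $L_1$. The kernel $\tilde L_1$ of $\tilde L\to A$ is generated by $\Gamma$-subgroups of order at most $Q$, so it is central. Hence $[\tilde L,\tilde L]$ has exponent dividing $p$, and the $q$th power map is a $\Gamma$-homomorphism $\tilde L\to\tilde L_1$.

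The kernel of this map contains $\hat B$. It also covers $A$, because $A$ is not a composition factor of $\tilde L_1$. So the kernel is all of $\tilde L$.

In particular $L_1$ has exponent dividing $q$. Filter $L_1/pL_1$ and $pL_1$ by their $O(a)$ generators, and call the resulting units attached. This gives (i). The extension in (ii) is abelian of exponent dividing $q$, and splits because $\hat B$ is injective over $\mathbb Z/q$. ∎

## 5. Centralizers of involutions

For a large 2-unit $A$, write $\mathrm{End}_\Gamma(A)=\mathbb F_{2^e}$ and $\dim A=em$. Call $A$ *special* if $m\le e$. Let $P$ be the intersection of $C$ with the kernels of the actions on all special units.

Specifying a special module costs $O(m^2e)=O((\dim A)^{3/2})$. So specifying $P$ costs $O(k^{3/2})$. By (F3), $C/P$ has $O(k/\sqrt J)=o(k)$ composition factors of order 2.

Fix $x\in\mathcal I$. On a module of characteristic 2 write $\partial_x=1+x$ and $T_x(A)=A^x/\partial_xA$. Put $[x,g]=xgx^{-1}g^{-1}$, and note that $x$ inverts this element. For a 2-unit $A_i$ and $j>i$ define
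$$D_i=\mathrm{span}\{[x,g]N_{i+1}: g\in PN_i,\ [x,g]\in N_i\},$$
$$L_{ij}=\{gN_{i+1}:g\in N_i\cap PN_j,\ [x,g]\in N_j\}.$$
Then $\partial_xA_i\le D_i\le A_i^x$ and $L_{ij}\le A_i^x$.

If $A_i$ is special, then $PN_i$ centralizes it, so the map $g\mapsto[x,g]N_{i+1}$ above is a homomorphism. In that case every element of $D_i$ has the form $[x,g]N_{i+1}$.

Put
$$t_i^-=\dim D_i/\partial_xA_i,\qquad t_i^+=\dim A_i^x/D_i,\qquad t_i=t_i^++t_i^-,$$
$$\ell_{ij}=\min(t_i,\dim A_i^x/L_{ij}).$$
Set these numbers to zero for the other factors. Let $\tau_j^\pm=\sum_{i<j}t_i^\pm$, and let $\tau^\pm$ be the full sums. All these quantities depend on $x$. Let $\nu$ be the sum of $\log|A_i|$ over the nonabelian factors.

**Lemma 6.** There is $\kappa=\frac5{16}\nu+o(k)$, with $\kappa\geq0$, such that for all $h\le j$,
$$\sum_{h\le i<j}\ell_{ij}\le\sum_{h\le i<j}t_i^-+\kappa.$$

*Proof.* Put $H_i=(PN_j\cap N_i)/N_j$, $H=H_h$ and $A_i'=H_i/H_{i+1}\le A_i$. The groups $A_i/A_i'$ are successive factors of $C/P$. So over the 2-units, the codimensions of the $A_i'$ sum to $o(k)$.

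Let $K_i=C_{H/H_i}(x)$. It acts on the $A_i'$-classes of involutions in the coset $A_i'x$ of $A_i'\rtimes\langle x\rangle$. Let $o_i$ be the length of the orbit of the class of $x$. The stabilizer is the image of $K_{i+1}$, so
$$|K_{i+1}|=|K_i|\,|C_{A_i'}(x)|/o_i.$$
Also $|K_j|=\prod_i|L_{ij}|$, where we now use the definition of $L_{ij}$ for all factors. Hence
$$\prod_{h\le i<j}|C_{A_i'}(x):L_{ij}|=\prod_{h\le i<j}o_i.$$
Take 2-adic valuations. The lemma follows from these bounds.

- If $A_i$ has odd order, then $o_i=1$.
- If $A_i$ is a thin 2-group, then $o_i\le|H^1(\langle x\rangle,A_i')|\le2^{\mathrm{rank}\,A_i}$.
- If $A_i$ is a 2-unit, then $o_i\le|D_i|/|\partial_xA_i'|$, so $v_2(o_i)\le t_i^-+\dim A_i/A_i'$.
- If $A_i=T^l$, then $v_2(o_i)\le\frac5{16}\log|A_i|$.

For the last bound we may assume $A_i'=A_i$. The action on classes factors through a subgroup of $\mathrm{Out}(T)\wr S_l$. Thus $v_2(o_i)\le l(1+v_2|\mathrm{Out}\,T|)$, and (F1) applies unless $T$ is $A_5$ or $A_6$. For those two groups, each coset of $T$ in $\mathrm{Aut}\,T$ contains at most two $T$-classes of elements with square 1. A pair of factors swapped by $x$ contributes one class, so $o_i\le2^l$. ∎

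## 6. The cost of one step

The *$\Delta$-case* means that $\Gamma=\langle\alpha\rangle*\langle\beta\rangle*\langle\gamma\rangle$ and $N\ge R\cap C$, where $R=\ker(\Gamma\to\Delta)$. Then $R$ centralizes $C/N$.

Let $B=A_j$ be a $p$-unit of dimension $b$. Suppose that we are given $P$, the subgroups $N_0,\dots,N_j$, the module $B$, and, if $p=2$, the subspace $D_j\le B$ for each $x\in\mathcal I$.

Let $\Phi\le\mathrm{Hom}_\Gamma(N_j,B)$ consist of the maps $f$ satisfying these conditions:

- if $p=2$, then $f([x,g])\in D_j$ whenever $g\in PN_j$ and $[x,g]\in N_j$;
- in the $\Delta$-case, $f(R\cap C)=0$.

The projection $N_j\to B$ lies in $\Phi$, so there are at most $|\Phi|$ choices for $N_{j+1}$.

**Coefficients.** If $p=2$, choose for each $x\in\mathcal I$ a decomposition $B=B^0\oplus B^+\oplus B^-$. Here $B^0$ is free over $\langle x\rangle$, the element $x$ fixes $B^\pm$ pointwise, and $D_j=\partial_xB\oplus B^-$. Thus $\dim B^\pm=t_j^\pm$.

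If $B$ is a small 2-unit, lift it to a $\Gamma$-module $\hat B$ that is free over $\mathbb Z/4$. We require $x$ to permute a basis of $\hat B^0$ freely and to act as $\pm1$ on $\hat B^\pm$. This is possible because $\Gamma$ is a free product. Identify $B$ with $2\hat B$. For all other units put $\hat B=B$.

**A filtration.** Let $i_0$ be least such that $N_{i_0}$ acts trivially on $\hat B$. For $i_0\le i\le j$ put
$$\Phi_i=\{f\in\mathrm{Hom}_\Gamma(N_i,\hat B):f|_{N_j}\in\Phi\}.$$
Let $S_i$ be the image of $\Phi_{i+1}$ in $E(A_i,\hat B)$. By §4.2,
$$|\Phi|=|\Phi_{i_0}|\prod_{i_0\le i<j}\frac{|S_i|}{|\mathrm{Hom}_\Gamma(A_i,\hat B)|}.\tag2$$

We have $\log|\Phi_{i_0}|=o(k)\log|B|$. For $i_0=0$ this holds because $C$ has a bounded number of generators. For $i_0>0$, the module $B$ is large and irreducible, and $A_{i_0-1}$ has no nonzero fixed vector on it. The Hochschild–Serre spectral sequence, with coprimality or (F2), gives $\dim H^2(\Gamma/N_{i_0},B)=O(b)$. Inflation–restriction then gives $\dim\Phi_{i_0}=O(b)$.

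If $A_i$ is thin or small, then $S_i\le E_0$. Indeed, $B$ is small or irreducible, so a nonzero map $\bigwedge^2A_i\to\hat B$ bounds $|\hat B|$ in terms of $J_1$. The extension then has order at most $Q$, so $C$ acts trivially on it, contradicting (1).

It follows that the factors other than $p$-units contribute only $o(k)\log|B|$ to the logarithm of (2).

For $\mathbb F_p\Gamma$-modules define the symmetric biadditive function
$$\varphi(A,B)=\sum_{x\in\mathcal I}\mathrm{rank}\big(1-x\mid\mathrm{Hom}(A,B)\big)+(d-1)\dim A\dim B.$$
Put $\eta_i=\sqrt{\dim A_i}$, $1$ or $0$ according as the unit $A_i$ is large, wide or attached. Then $\sum\eta_i=o(k)$.

**Lemma 7.** Let $A=A_i$ be a $p$-unit with $i_0\le i<j$, and let $V=\mathrm{Hom}(A,B)$. Then
$$\log_p|S_i|-\dim V^\Gamma\le\varphi(A,B)+\sum_{x\in\mathcal I}(t_i^+t_j^-+\ell_{ij}t_j^+)+O(\eta_ib).\tag3$$

In the $\Delta$-case with $p=2$, suppose that $A$ is large or $\hat B=B$. Then we may subtract from the right side the rank of $\partial_\beta$ on a space
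$$U_\alpha=\partial_\alpha V\oplus(Y^-\otimes B^-)\oplus(Y^+\otimes B^+).$$
Here scalars may have been extended, and $Y^-,Y^+\le(A^*)^\alpha$ embed in $T_\alpha(A^*)$, with dimensions $t_i^+$ and $\ell_{ij}$ respectively.

The lemma remains true with $\hat B=B$ for small 2-units $B$, provided we put $\eta_i=1$ for attached 2-units.

*Proof.* Write $S=S_i$ and $a=\dim A$.

Since $A$ is a cyclic module, $|E_0:E_1|\le p^b$. If $A$ is attached, then $S\le E_1$. For small $B$ this is Lemma 5(ii), and for large $B$ it holds because $\mathrm{Hom}_\Gamma(A,B)=0$. This is the only place where the lift to $\mathbb Z/4$ is needed, which justifies the last sentence of the lemma.

**Odd $p$.** Pullback by $-1\in\mathrm{Aut}_\Gamma(A)$ acts as $-1$ on $E_0$ and trivially on $E/E_0$. So $E=E_0\oplus E_+$, where $E_+$ is the fixed subgroup. The map $\rho$ vanishes on $E_+$, so (1) gives $S\cap E_+=0$. Hence $|S|\le|E_0|$. Since $\dim H^1(\Gamma,V)-\dim V^\Gamma=\varphi(A,B)$, we obtain (3).

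**Local conditions for $p=2$.** Fix $x\in\mathcal I$, and let $\pi^\pm:\hat B\to\hat B^\pm$ be the projections. For $\varepsilon\in E$ and $v\in A^x$ with lift $\tilde v$, put
$$\lambda^+(\varepsilon)(v)=\pi^+({}^x\tilde v\,\tilde v^{-1}),\qquad\lambda^-(\varepsilon)(v)=\pi^-({}^x\tilde v\,\tilde v).$$
These values lie in $B^\pm$, do not depend on the lift, and are additive in $\varepsilon$. As a function of $v$, $\lambda^+$ is additive, while $\lambda^-$ is quadratic with polarization $\pi^-\omega$. For $\varepsilon\in S$,
$$\lambda^+(\varepsilon)\text{ vanishes on }L_{ij},\qquad\lambda^-(\varepsilon)\text{ vanishes on every }[x,g]N_{i+1}\in A.\tag4$$
The first statement follows from the definition of $\Phi$. The second holds because $x$ inverts $[x,g]$.

A class in $E_1$ is represented by a cocycle $(u_x)_{x\in\mathcal X}$, where $u_x\in V$ and $\partial_xu_x=0$ for $x\in\mathcal I$. For such a class, $\lambda^\pm=\pi^\pm u_x|_{A^x}$. If (4) holds, the $B^+$-coordinates of $u_x$ vanish on $L_{ij}$ and its $B^-$-coordinates vanish on $D_i$. So $u_x$ lies in a space
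$$U_x=\partial_xV\oplus(Y^-\otimes B^-)\oplus(Y^+\otimes B^+),\qquad\dim Y^-=t_i^+,\quad\dim Y^+=\ell_{ij}.\tag5$$
The coboundaries satisfy (5) and have dimension $ab-\dim V^\Gamma$. This proves (3) for $S\cap E_1$ in place of $S$.

That settles (3) for small $A$. If $A$ is large and not special, then
$$\dim\omega(E)\le\dim\mathrm{Hom}_\Gamma(A,V)\le eb\le\sqrt a\,b,$$
so (3) holds in this case too.

**The relation in the $\Delta$-case.** Let $E'\le E$ consist of the extensions for which $\tilde A^R$ maps onto $A$. It contains $S$ and is invariant under $\mathrm{Aut}_\Gamma(A)$.

For a cocycle $u$ representing an element of $E'\cap E_1$, the restriction $u|_R$ defines a $\Gamma$-map $A\to\mathrm{Hom}(R,B)$. Its image lies in the image of $\hat B$ under $z\mapsto(g\mapsto(g-1)z)$. The latter image is zero if $\hat B=B$, and otherwise has only composition factors of order at most $2^J$. Under our hypotheses, therefore, $u|_R=0$.

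This gives $\partial_\beta u_\alpha=\partial_\alpha u_\beta$, which imposes at least $\mathrm{rank}(\partial_\beta|U_\alpha)$ independent conditions.

**Special $A$.** Here we replace the elements of $S$ by leading terms that lie in $E_1$.

Put $F=\mathrm{End}_\Gamma(A)=\mathbb F_{2^e}$ and $a=em$, so $m\le\sqrt a$ and $e\ge3$. Let $\mathcal O$ be the unramified extension of $\mathbb Z_2$ with residue field $F$. Since $F^\times$ has odd order, $E\otimes\mathcal O$ is a direct sum of weight spaces for $F^\times$, with weights in $\mathbb Z/(2^e-1)$. The length of $S\otimes\mathcal O$ is $\log|S|$.

Extend $\rho,\omega,\lambda^\pm$ linearly. They preserve weights, and (1) and (4) persist. Write
$$\mathrm{Hom}_{\mathbb F_2}(A,F)=X_0\oplus\dots\oplus X_{e-1},$$
where $X_\sigma$ has weight $2^\sigma$. Each $X_\sigma$ is absolutely irreducible of dimension $m$. Squaring functions maps $X_\sigma$ onto $X_{\sigma+1}$, with indices modulo $e$. Put $Z_\sigma=X_\sigma+\dots+X_{e-1}$ and $Z_e=0$.

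Let $\varepsilon_\sigma$ be the component of $\varepsilon$ of weight $2^\sigma$, and put
$$S^\sigma=\{\varepsilon\in S\otimes\mathcal O:\varepsilon_0=\dots=\varepsilon_{\sigma-1}=0\}.$$
By (1) and the symmetry of $\omega$,
$$\omega(\varepsilon)\in Z_\sigma\otimes Z_\sigma\otimes B\qquad(\varepsilon\in S^\sigma).\tag6$$
The only weights of $E_0\otimes\mathcal O$ are the $2^\sigma$, so $S^e=0$. Thus $\log|S|$ is the sum of the lengths of the leading-term modules $\{\varepsilon_\sigma:\varepsilon\in S^\sigma\}$.

The weight $2^\sigma$ part of $\omega$ lies in $(X_{\sigma-1}\otimes X_{\sigma-1}\otimes B)^\Gamma$, which has dimension at most $b$. So $\sigma=0$ contributes $O(mb)$. For $\sigma\ge1$, (6) gives $\varepsilon_\sigma\in E_0\otimes\mathcal O$. At a total loss of at most $b$, we may restrict to leading terms in $E_1\otimes\mathcal O$. In the $\Delta$-case these also lie in $E'\otimes\mathcal O$, and so satisfy the relation above.

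It remains to recover (5) for these leading terms. Let $\psi\in X_\sigma$ be a $B^+$-coordinate of the corresponding $u_x$. By (4),
$$\psi|_{L_{ij}}\in Z_{\sigma+1}|_{L_{ij}}.$$
Summed over $\sigma\geq1$, the spaces of such $\psi$ have dimension at most $a-\dim L_{ij}$.

Now let $\psi$ be a $B^-$-coordinate. Consider the functions $A^x\to F$ of degree at most 2 that vanish at 0. Their weight spaces are the spans of products $X_cX_{c'}$, and polarization is injective on these when $c\ne c'$. By (6) and the definition of $S^\sigma$, all coordinates of $\lambda^-(\varepsilon)-\lambda^-(\varepsilon_\sigma)$ therefore lie in $Z_\sigma Z_\sigma$.

Because $A$ is special, $\lambda^-(\varepsilon)$ vanishes on all of $D_i$. Hence $\psi|_{D_i}$ is a quadratic form in a basis of $Z_\sigma|_{D_i}$. It is additive, so polarization shows that only squares occur. Thus
$$\psi|_{D_i}\in(Z_{\sigma+1}+X_0)|_{D_i}.$$
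Summed over $\sigma\ge1$, the spaces of such $\psi$ have dimension $a-\dim D_i$.

All the coordinates vanish on $\partial_xA$, and both families of spaces contain $\partial_xX_\sigma$ for $\sigma\ge1$. We obtain (5) over $F$, with each $\dim Y^\pm$ too large by at most $m$. Removing the excess loses $O(mb)$. ∎

The right side of (3), even after the permitted subtraction, is at least $-\dim V^\Gamma$ before the error term, because it counts a space containing the coboundaries. If $i<i_0$, then $B$ is large and $\dim V^\Gamma\le\eta_ib$. We may therefore sum (3) over **all** $p$-units with $i<j$ when bounding $\log_p|\Phi|$.

## 7. Proof of the upper bound in Theorem 3(a)

The *profile* of a series records the kinds, orders and ranks of its factors, and all the numbers $t_i^\pm$. Choosing the profile and $P$ costs $o(k^2)$. Fix both, and choose $N_1,N_2,\dots$ in turn.

**Nonabelian steps.** If $A_j=T^l$, then $N_{j+1}$ is the intersection of $N_j$ with the kernel of a homomorphism $\Gamma\to\mathrm{Aut}(T)\wr S_l$. This costs $O(\log|A_j|\log k)$, and so $o(k^2)$ in total.

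**Thin steps.** There are boundedly many choices for the module $B=A_j$. Apply (2) with $\hat B=B$ and $\Phi=\mathrm{Hom}_\Gamma(N_j,B)$.

For abelian $A_i$, §4.2 gives $|S_i|\le|A_i|^{O(\mathrm{rank}\,B)}$. Here $\omega(S_i)=0$ unless $A_i$ is large, and in that case irreducibility gives $|\omega(S_i)|\le|\mathrm{Hom}(A_i,B)|$. So the step costs $O(k\,\mathrm{rank}\,B)+o(k)\log|B|$. The total is again $o(k^2)$.

**Unit steps.** A small module has boundedly many possibilities. A large one is an irreducible module for $\Gamma/N_j$, so it has at most $|\Gamma:N_j|$ possibilities. There are at most $k/J$ large units. Choosing all the modules therefore costs $o(k^2)$.

Choosing $D_j$ costs at most $t_j^+t_j^-+O(1)$ for each $x$. By Lemmas 6 and 7, up to errors summing to $o(k^2)$, a 2-unit step costs at most
$$\sum_{i<j}\varphi(A_i,A_j)+\sum_{x\in\mathcal I}\Big(\tau_j^+t_j^-+(\tau_j^-+\kappa)t_j^++t_j^+t_j^-\Big),\tag7$$
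where $i$ runs over 2-units. For odd $p$, the cost is at most $\log p\sum_{i<j}\varphi(A_i,A_j)$, summed over $p$-units.

Let $W_p$ be the direct sum of the $p$-units, and put $k_p=\log|W_p|$. Then
$$\sum_{i<j}\varphi(A_i,A_j)=\tfrac12\varphi(W_p,W_p)-\tfrac12\sum_i\varphi(A_i,A_i).$$
Counting coboundaries gives $\varphi(A_i,A_i)\ge-\dim\mathrm{End}_\Gamma(A_i)$. Also $\sum_i\log|\mathrm{End}_\Gamma(A_i)|=o(k^2)$, since each unit is bounded or irreducible.

For odd $p$, the rank of $1-x$ on $\mathrm{End}\,W_p$ is at most $\frac12(\dim W_p)^2$. So the $p$-units contribute at most $\mu k_p^2/(2\log p)$, apart from the errors.

For $p=2$, that rank is $\frac12\big(k_2^2-(\tau^++\tau^-)^2\big)$. The bracket in (7) sums over $j$ to $\tau^+\tau^-+\kappa\tau^+$, and
$$\tau^+\tau^-+\kappa\tau^+-\tfrac14(\tau^++\tau^-)^2\le\tfrac12\kappa k_2+\tfrac14\kappa^2-\tfrac14(\tau^+-\tau^--\kappa)^2.$$
Since $r\le6\mu$, we have
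$$\tfrac\mu2k_2^2+r\left(\tfrac12\kappa k_2+\tfrac14\kappa^2\right)\le\tfrac\mu2(k_2+3\kappa)^2.$$
Finally, $3\kappa=\frac{15}{16}\nu+o(k)$ and $(\log3)^{-1/2}<\frac{15}{16}$. The total cost is therefore at most
$$\frac\mu2\Big(k-\frac{k-k_2}{16}\Big)^2-\frac14\sum_{x\in\mathcal I}(\tau^+-\tau^--\kappa)^2-\frac12\sum_{2\text{-units}}\varphi(A_i,A_i)+o(k^2).\tag8$$
This is at most $\mu k^2/2+o(k^2)$. ∎

## 8. Proof of Theorem 3(b)

For an $\mathbb F_2V_4$-module $A$, let $n(A)$ be the least rank of $\partial_x$ among the three involutions $x\in V_4$.

**Lemma 8.** Let $A$ and $B$ be $\mathbb F_2V_4$-modules.

(i) The rank of $\partial_\alpha\partial_\beta$ on $A\otimes B$ is at least $n(A)n(B)/16$.

(ii) For subspaces $A'\le A$ and $B'\le B$, also after extending scalars, the rank of $\partial_\beta$ on $A'\otimes B'$ is at least $\dim A'\cdot\mathrm{rank}(\partial_\beta|B')$. The symmetric bound also holds.

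*Proof.* Write $X=\partial_\alpha$ and $Y=\partial_\beta$.

(i) The claim is clear if either module is free, and $n$ is additive when a free summand is split off. So assume that $XY=0$ on both modules. The operator in question is then $X\otimes Y+Y\otimes X$.

On any subspace of $A$ of codimension less than $n(A)$, the maps $X$, $Y$ and $X+Y$ are nonzero. So $X$ and $Y$ are linearly independent there, and two matrix entries witness this.

We can therefore choose successively $\lceil n(A)/4\rceil$ subspaces $A_c$ and maps $q_c:A\to\mathbb F_2^2$ with two properties: $q_cX$ and $q_cY$ are independent on $A_c$, and both vanish on $A_{c'}$ for $c'>c$. Each choice uses up codimension at most four. Do the same for $B$.

Restricting and projecting the operator gives a block triangular matrix with at least $n(A)n(B)/16$ diagonal blocks. Each is nonzero by independence.

(ii) The operator has the same kernel as $Y\otimes1+1\otimes Y$. Choose $B''\le B'$ of dimension $\mathrm{rank}(Y|B')$ on which $Y$ is injective. Suppose that $w\in A'\otimes B''$ and $(Y\otimes1)w=(1\otimes Y)w$. Applying $Y\otimes1$ gives $(Y\otimes Y)w=0$. Injectivity gives $(Y\otimes1)w=0$, and then $w=0$. ∎

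Each ordered pair of distinct involutions of $V_4$ can serve as $(\alpha,\beta)$, and gives an epimorphism $\Gamma=C_2*C_2*C_2\to\Delta$. All six map $C$ onto the same verbal subgroup of $\Delta$. So we may construct the series in $\Delta$, and then pull it back to $C$ under any of the six labellings.

For a 2-unit $A_i$ put $n_i=n(A_i)$. With $x=\alpha$, let $y_i$ be the rank of $\partial_\beta$ on $T_\alpha(A_i)$, let $y_i^-$ be its rank on $\bar D_i=D_i/\partial_\alpha A_i$, and put $y_i^+=y_i-y_i^-$. The actions of $\alpha$ and $\beta$ on $C/N$ commute, so $\bar D_i$ is $\beta$-invariant. Hence
$$y_i^-\le t_i^-/2,\qquad y_i\le t_i/2.$$
Add all these numbers, for all six labellings, to the profile. This still costs $o(k^2)$.

Suppose that Theorem 3(b) fails. Along some sequence $k\to\infty$, one profile then accounts for $2^{k^2/4-o(k^2)}$ subgroups. Since $\mu=\frac12$, (8) gives, for every labelling,
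$$k_2=k-o(k),\qquad\kappa=o(k),\qquad\tau^+-\tau^-=o(k).\tag9$$
Moreover, any further saving in the count for this profile must be $o(k^2)$. We will find a larger one.

### Step 1: a set of units on which the relation can be used

Pass to a subsequence on which one of the following holds.

- The ratio $k_L/k$ is bounded away from zero. Let $\mathcal G$ index the large 2-units.
- $k_L=o(k)$. Let $\mathcal G$ index all the 2-units, and use $\hat B=B$ throughout. By Lemma 5(i), the errors remain $o(k^2)$.

In both cases $|\mathcal G|=o(k)$, and the units in $\mathcal G$ have total dimension $\Omega(k)$. The subtraction in Lemma 7 is available whenever $i$ or $j$ lies in $\mathcal G$.

### Step 2: on most of these units some involution is nearly trivial

Since $U_\alpha\supseteq\partial_\alpha V$, Lemma 8(i) saves $n_in_j/16$ for each pair $i<j$ in $\mathcal G$.

Coboundaries in $\mathrm{End}\,A_i$ also satisfy $\partial_\beta u_\alpha=\partial_\alpha u_\beta$. So the diagonal terms in (8) satisfy
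$$\varphi(A_i,A_i)\ge n_i^2/16-\dim\mathrm{End}_\Gamma(A_i).$$
The combined saving is $(\sum_{\mathcal G}n_i)^2/32-o(k^2)$. Therefore $\sum_{\mathcal G}n_i=o(k)$.

Choose the labelling so that
$$\mathcal G'=\{i\in\mathcal G:\mathrm{rank}(\partial_\alpha|A_i)=n_i\}$$
carries at least a third of the dimension of $\mathcal G$. From now on all $t$, $\tau$ and $\ell$ refer to $x=\alpha$.

Each unit is cyclic, so $\partial_\alpha A_i+\partial_\beta A_i+\partial_\gamma A_i$ has codimension at most one. Also $\partial_\gamma$ has rank at most $\frac12\dim A_i$. For $i\in\mathcal G'$, passing from $A_i$ to $T_\alpha(A_i)$ lowers the rank of $\partial_\beta$ by at most $2n_i$. Thus
$$y_i\ge\tfrac12\dim A_i-1-3n_i\qquad(i\in\mathcal G').\tag{10}$$
Put $\Theta=\sum_{\mathcal G'}y_i$. Then $\Theta=\Omega(k)$. Since $\tau^++\tau^-\ge2\Theta$, (9) gives
$$\tau^\pm\ge\Theta-o(k).\tag{11}$$

### Step 3: three alternative savings

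Let $\Theta_h=\sum_{i\in\mathcal G',\,i\le h}y_i$. We claim that any one of the following may be subtracted from (7):

- **(S1)** $\frac12(\tau_j^+y_j^-+\tau_{j+1}^-y_j^+)$, if $j\in\mathcal G'$;
- **(S2)** $t_j^-(\Theta_h-\tau^-_{h+1})$, if $j>h$;
- **(S3)** $t_j^+(\Theta_h-\tau^+_{h+1})$, if $j>h$.

For (S1), note that $\partial_\beta$ has rank at least $y_j^\pm$ on $B^\pm$. Lemma 8(ii), applied to $Y^-\otimes B^-$, saves $\tau_j^+y_j^-$. Applied instead to $Y^+\otimes B^+$, it replaces $(\tau_j^-+\kappa)t_j^+$ by $(\tau_j^-+\kappa)(t_j^+-y_j^+)$, saving at least $\tau_j^-y_j^+$. We may use the average of these two savings.

There is an additional saving in the choice of $\bar D_j$. First choose $\bar D_j\cap\ker\partial_\beta$, of dimension $t_j^--y_j^-$, inside a space of dimension $t_j-y_j$. Then choose the rest of $\bar D_j$. This costs at most
$$(t_j^--y_j^-)(t_j^+-y_j^+)+y_j^-t_j^++O(1)\le t_j^-t_j^+-\tfrac12t_j^-y_j^++O(1).$$
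Together these give (S1).

For (S2), take $i\in\mathcal G'$ with $i\le h$. The image of $Y^-$ has codimension $t_i^-$ in $T_\alpha(A_i^*)$, so $\partial_\beta$ has rank at least $y_i-t_i^-$ on $Y^-$. Apply Lemma 8(ii) and sum over $i$.

For (S3), and the same $i$, the rank of $\partial_\beta$ on $Y^+$ is at least $y_i-(t_i-\ell_{ij})$. So the indices $i\le h$ contribute at most $\tau_{h+1}^++\tau_{h+1}^--\Theta_h$ to the coefficient of $t_j^+$. By Lemma 6, the indices $h<i<j$ contribute at most $\tau_j^--\tau_{h+1}^-+\kappa$. This gives (S3).

### Step 4: the contradiction

Let $h$ be least with $\Theta_h\ge\Theta/2$. Then also $\sum_{j\in\mathcal G',\,j\ge h}y_j\ge\Theta/2$.

If $\tau_{h+1}^-\le\Theta/4$, sum (S2) over $j>h$. By (11), this saves at least $\frac\Theta4\big(\frac{3\Theta}4-o(k)\big)$. If $\tau_{h+1}^+\le\Theta/4$, then (S3) gives the same saving.

Otherwise $\tau_{j+1}^\pm\ge\Theta/4$ for all $j\ge h$. There are two subcases.

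- Some $j\in\mathcal G'$ with $j\ge h$ has $t_j^+\ge\Theta/8$. By (10) and $y_j^-\le t_j^-/2$, we have $y_j^+\ge t_j^+/2-o(k)$. So (S1) saves at least $\frac\Theta8\big(\frac\Theta{16}-o(k)\big)$.
- There is no such $j$. Then $\tau_j^+\ge\Theta/8$ for all $j\in\mathcal G'$ with $j\ge h$. Summing (S1) over these $j$ saves at least $\frac\Theta{16}\cdot\frac\Theta2$.

In every case the saving is $\Omega(k^2)$, a contradiction. This proves Theorem 3(b), and completes the proofs of Theorems 1 and 2. ∎
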